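\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{corr}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{hypo}{Hypothesis}[section]
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator*{\esup}{ess\,sup}
\newcommand{\R}{\mathbb R}
\newcommand{\G}{\overline G}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\Q}{\mathcal Q}
\newcommand{\PP}{\mathscr P}
\newcommand{\one}{\mathbf 1}
\numberwithin{equation}{section}

\begin{document}
\title{Large time behaviour of mean curvature flow with contact angle boundary conditions: convergence to a terrace of translating solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract:} We study graphs moving by forced mean curvature in a cylinder with a prescribed contact angle, without the convexity or smallness assumptions that make the ergodic problem solvable. In every dimension, $u(T,x)/T$ converges almost everywhere to a function $\Lambda(x)$, for which we give a variational formula. If the cross-section has dimension at most three, or is a torus of dimension at most seven, stable capillary hypersurfaces cut $\{\Lambda\ne0\}$ into chambers, and in each chamber the solution converges to a translating soliton. No nondegeneracy is assumed. For a constant angle other than $\pi/2$ without forcing, and for a positive periodic forcing, finitely many chambers fill the whole domain.

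\section{Introduction}
The subject of this paper is the behaviour, as $t\to+\infty$, of the solution of the nonlinear Neumann problem
\begin{equation}\label{P}
\begin{cases}
\partial_tu=F[u]:=\sqrt{1+|\nabla u|^2}\,\Big(\dv\dfrac{\nabla u}{\sqrt{1+|\nabla u|^2}}+f(x)\Big)&\text{in }\R_+\times G,\\
\partial_\nu u=\beta(x)\sqrt{1+|\nabla u|^2}&\text{on }\R_+\times\partial G,\\
u(0,\cdot)=h&\text{in }\G.
\end{cases}
\end{equation}
Here $d\ge2$ and $G\subset\R^d$ is a smooth bounded connected open set with outer normal $\nu$. The data $f,\beta,h$ are smooth, $|\beta|<1$, and $h$ satisfies the boundary condition. We also allow $G=\mathbb T^d$, in which case all boundary terms are absent. The associated ergodic problem is
\begin{equation}\label{E}
F[v]=\lambda\ \text{ in }G,\qquad \partial_\nu v=\beta\sqrt{1+|\nabla v|^2}\ \text{ on }\partial G,
\end{equation}
and its solutions are the translating solitons $v(x)+\lambda t$.

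For uniformly parabolic Neumann problems, the ergodic problem governs the large time behaviour; see Barles and Da Lio \cite{BDL} and Da Lio \cite{DL}. Our starting point is the work of Hu and Madec \cite{HM} on semilinear equations in convex domains. They prove first that $u(T,x)/T\to\lambda$, and then that $u(T,x)-\lambda T-v(x)$ converges exponentially to a constant. Their coupling argument uses a nondegenerate diffusion. In \eqref{P} the diffusion degenerates where the gradient is large, and \eqref{E} may have no solution. We ask what takes the place of the expansion $\lambda T+v(x)$.

The known convergence theorems for the contact angle problem concern cases where \eqref{E} is solvable. With $f=0$, Huisken \cite{Hu} treats $\beta=0$, Altschuler and Wu \cite{AW} treat strictly convex planar domains with slowly varying angle, and Gao, Ma, Wang and Weng \cite{GMWW} treat strictly convex domains with small $\beta$. Gao, Lou and Xu \cite{GLX} add a constant forcing and dispense with convexity when it is large; see \cite{Zh,CY} for Riemannian and anisotropic versions. In a general domain, Guan \cite{Gu} proves global existence, and Casteras, Heinonen, Holopainen and de Lira \cite{CHHL} prove convergence assuming that a soliton exists.

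On the torus, \eqref{P} describes a front in a laminar medium. Different parts of such a front can move at different speeds (Cardaliaguet, Lions and Souganidis \cite{CLS}, Caffarelli and Monneau \cite{CM}). Cesaroni and Novaga \cite{CN} describe the fastest part by a generalized travelling wave, see also \cite{CMN}. Gao and Kim \cite{GK} obtain the largest and smallest speeds, with partial waves at these speeds. To our knowledge the remainder of the front has not been described, and even the existence of its speed was not known in general.

We prove two results.
\begin{enumerate}
\item In every dimension, $u(T,x)/T\to\Lambda(x)$ almost everywhere. The function $\Lambda$ is independent of $h$, and its sublevel sets are the largest sets satisfying an explicit trace inequality (Theorem \ref{first}).
\item If $d\le3$, or $G=\mathbb T^d$ and $d\le7$, then $\{\Lambda\neq0\}$ splits into chambers $Q$. Each carries a soliton $(v_Q,\lambda_Q)$ which is infinite on the walls of $Q$, and for every $h$,
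\[
u(T,x)-u(T,x_Q)\longrightarrow v_Q(x)-v_Q(x_Q),\qquad \partial_tu(T,x)\longrightarrow\lambda_Q\qquad(x,x_Q\in Q\cap G)
\]
as $T\to+\infty$ (Theorem \ref{second}). Walls may be degenerate, and adjacent chambers may have the same speed.
\end{enumerate}
This is a geometric counterpart of convergence to a propagating terrace for one-dimensional reaction--diffusion equations \cite{FM,DGM,Po}. The zero number arguments of \cite{DGM,Po} are not available here. The restriction on $d$ serves only to make the walls smooth. We obtain no rate of convergence, and on $\{\Lambda=0\}$ we prove only that $u=o(T)$. That set is negligible in the applications of Section 5.

The proof starts from the observation that $\min_t(u-ct)$ and $\max_t(u-ct)$ are a weak supersolution and a weak subsolution of $F=c$. The first produces a set satisfying a trace inequality, and on such a set the second is finite. This gives $\Lambda$. We then construct the chambers from the top down, show that the solution stays steep and keeps its speed in each of them, and conclude with a monotonicity formula. Several tools are borrowed. The exponentially weighted energy goes back to \cite{FM}, its convex form for \eqref{P} is from \cite{CN}, and its use in frames of nearby speeds is due to Risler \cite{Ri}. Limits with infinite values are in the spirit of Miranda's generalized solutions \cite[Chapter 16]{Gi}.

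Section 2 fixes the notation and Section 3 collects the tools. The two theorems are proved in Section 4. Section 5 treats constant angles and laminar media.

\section{Notations}
Topological notions are relative to $\G$, so an open set may contain part of $\partial G$. Perimeters and total variations are relative to $G$, and integrals are over $G$ unless otherwise indicated. For Lipschitz $\phi$ we set
\[
W_\phi=\sqrt{1+|\nabla\phi|^2},\qquad X_\phi=\nabla\phi/W_\phi,\qquad\zeta_\phi=1/W_\phi .
\]
Then $|X_\phi|^2+\zeta_\phi^2=1$, $X_\phi\cdot\nabla\phi=W_\phi-\zeta_\phi$ and $|\nabla\phi|(1-|X_\phi|)\le1$.

Fix a smooth field $Y$ with $Y=\beta\nu$ on $\partial G$ and $|Y|\le\kappa<1$. For $\eta\in BV(G)$ put
\[
\ell(\eta)=\int f\eta+\int_{\partial G}\beta\eta=\int(f+\dv Y)\eta+\int Y\cdot\nabla\eta,\qquad \F(\eta)=\int|\nabla\eta|-\ell(\eta).
\]
For $c>0$, a set $D$ of finite perimeter and a Lipschitz function $w\ge0$, put
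\[
J^D_c(w)=\int_D\sqrt{c^2w^2+|\nabla w|^2}-\ell(w\one_D)-\int w\,|\nabla\one_D| .
\]
We call $D$ \emph{$c$-slow} if $J_c^D(w)\ge0$ for all such $w$.

We use the following facts from \cite{AFP}. For continuous $w\ge0$, the functionals $\eta\mapsto\int w(|\nabla\eta|\pm Y\cdot\nabla\eta)$ are lower semicontinuous in $L^1$; they dominate $(1-\kappa)\int w|\nabla\eta|$. Smooth functions are strictly dense in $BV(G)$. Traces, and integrals of continuous one-homogeneous functions of $\nabla\eta$, are continuous under strict convergence.

The change $(u,f,\beta)\to(-u,-f,-\beta)$ preserves the form of \eqref{P}; we refer to it as symmetry. The constant $C$ may change from line to line.

\section{Preliminaries}
\subsection{The parabolic and the discounted problem}
The next lemma follows Korevaar's method \cite{Ko,Gu,CHHL}. We include the proof to cover the forcing and the discount.

\begin{lemm}\label{exist}
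Problem \eqref{P} has a unique global classical solution, smooth for $t>0$. The uniform distance between two solutions does not increase. For $0<\alpha\le1$, the equation $F[v_\alpha]=\alpha v_\alpha$ with the same boundary condition has a unique smooth solution. There is $M$ such that $|\partial_tu|\le M$ and $|\alpha v_\alpha|\le M$.

Let $\phi$ be $v_\alpha$, or $u(t_0,\cdot)$ with $t_0\ge1$. If $\phi\le\phi(x_0)+m$ on $\overline B_r(x_0)\subset G$, or $\phi\ge\phi(x_0)-m$ there, then $|\nabla\phi(x_0)|\le C(r,m)$.
\end{lemm}
\begin{proof}
The comparison principle gives uniqueness, the contraction property and the bounds, with $M=\|F[h]\|_\infty+2\|h\|_\infty$. By the standard theory of oblique problems \cite{L1,L2}, with continuation in $(\tau f,\tau\beta)$ for $v_\alpha$, existence follows once the gradient is bounded in terms of the uniform norm.

We write $u$ for either solution. Let $\mathbf n=(-X,\zeta)$ be the normal of its graph $\Gamma$, let $A$ be the second fundamental form, and let $e=\nabla^\Gamma u=(\zeta X,|X|^2)$. In the parabolic case put $\alpha=0$ and $\PP=\frac d{dt}-\Delta^\Gamma$, the derivative being along the normal motion. In the elliptic case put $\PP=-\Delta^\Gamma-\alpha u\,e\cdot\nabla^\Gamma$. In both cases $\PP$ is bounded on the coordinate functions, and $\PP\mathbf n=|A|^2\mathbf n-\nabla^\Gamma f+\alpha\zeta e$. With $\gamma=1-X\cdot Y\in[1-\kappa,2]$ this gives
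\[
\PP\zeta=|A|^2\zeta+O(\zeta),\qquad\PP\gamma=|A|^2(\gamma-1)+O(1+|A|).
\]

Let $\rho$ be smooth with $\nabla\rho=-\nu$ on $\partial G$, and let $Z=\log(\gamma/\zeta)+S\rho+Ku$. It suffices to show, for suitable constants $S$ and $K\geq2$, that $K\zeta\le1$ is impossible at a maximum of $Z$ (at positive time, in the parabolic case).

Put $a=I-X\otimes X$. On $\partial G$ the field $X-Y$ is tangential and $X\cdot\nu=\beta$, so
\[
a\nu\cdot\nabla(\gamma/\zeta)=W\,\nu\cdot\partial_{X-Y}X+O(W)=O(W),\qquad a\nu\cdot\nabla u=\beta\zeta,\qquad a\nu\cdot\nu=1-\beta^2 .
\]
A boundary maximum would give $0\le a\nu\cdot\nabla Z\le C-S(1-\kappa^2)$. We fix $S$ so that this fails.

At an interior maximum, $\nabla^\Gamma\log\zeta=\nabla^\Gamma\log\gamma+b$ with $b=S\nabla^\Gamma\rho+Ke$. Hence
\[
0\le\PP Z\le-|A|^2/\gamma+C(|A|+K)-2b\cdot\nabla^\Gamma\log\gamma-|b|^2.
\]
By the symmetry of $A$ we have $e\cdot\nabla^\Gamma\gamma=Y\cdot\nabla^\Gamma\zeta+O(1)$. Also $K|\nabla^\Gamma\zeta|\le|\nabla^\Gamma\log\zeta|\le C(|A|+K)$. Thus $0\le-|A|^2/2+C(|A|+K)-K^2/4$, which is false for large $K$.

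For the local estimate we treat the upper bound, and increase $m$ so that it holds on $[t_0-1,t_0]\times B_r(x_0)$. Let
\[
\sigma=\tfrac12+t-t_0-\frac{|x-x_0|^2}{r^2}+\frac{u-\phi(x_0)}{2m},\qquad\eta=e^{K\sigma}-1,
\]
without the time term in the elliptic case. Then $\eta\le0$ on the parabolic boundary. At the positive maximum of $\eta/\zeta$ we have $\PP\eta\ge-C\eta$, so $K^2|\nabla^\Gamma\sigma|^2\le C(K+1)$. On the other hand $|\nabla^\Gamma\sigma|\ge e\cdot\nabla^\Gamma\sigma\ge|X|^2/(2m)-2\zeta/r$. For large $K=K(r,m)$ this bounds $\zeta$ from below at that point, and hence at $(t_0,x_0)$.
\end{proof}

\subsection{Profiles and equilibria}
Let $\A$ be the set of $\phi\in C^\infty(\G)$ which satisfy the boundary condition and $|F[\phi]|\le M$. It contains all vertical translates of $u(t,\cdot)$ and $v_\alpha$. For $\phi\in\A$,
\begin{equation}\label{weak}
\ell(\eta)=\int X_\phi\cdot\nabla\eta+\int F[\phi]\zeta_\phi\,\eta,\qquad\eta\in BV(G).
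\end{equation}

\begin{lemm}[Density]\label{dens}
There are $r_0,\varepsilon_0>0$ such that, for $\phi\in\A$, $x\in\G$ and $r\le r_0$, each of the sets $\{\phi>\phi(x)-r\}$ and $\{\phi<\phi(x)+r\}$ meets $B_r(x)\cap G$ in measure at least $\varepsilon_0r^d$.
\end{lemm}
\begin{proof}
Let $m(s)>0$ be the volume of the part of the subgraph within distance $s$ of $(x,\phi(x))$. The field $(Y-X_\phi,\zeta_\phi)$ is tangent to $\partial G\times\R$, has bounded norm and divergence, and has normal component at least $1-\kappa$ on the graph. So the graph has area at most $C(m+m')$ in that ball. The Sobolev inequality in $G\times\R$ gives $m^{d/(d+1)}\le C(m+m')$, and therefore $m(r)\ge2\varepsilon_0r^{d+1}$ for small $r$. Projecting to $G$ proves the first claim. The second is symmetric.
\end{proof}

\begin{defi}
A set $E$ of finite perimeter is an \emph{equilibrium} if it is critical for $\F(\one_E)$ under all smooth flows tangent to $\partial G$, and minimizes $\F(\one_E)+\int_E\varrho$ among all sets for some function $\varrho$ with $|\varrho|\le M$.
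\end{defi}

\begin{lemm}[Profiles]\label{prof}
Every sequence $\phi_j\in\A$ has a subsequence converging a.e.\ to a function $U:G\to[-\infty,+\infty]$, called a profile, with $X_{\phi_j}\rightharpoonup X$ and $F[\phi_j]\zeta_{\phi_j}\rightharpoonup\varrho$ weakly-$*$. Moreover:
\begin{enumerate}
\item The sets $\{U=+\infty\}$ and $\{U>-\infty\}$ are equilibria. If $D$ is the complement of either, or $D=G$, then for all Lipschitz $w$,
\begin{equation}\label{cal}
\ell(w\one_D)+\int w|\nabla\one_D|=\int_D(X\cdot\nabla w+\varrho w).
\end{equation}
\item In an open set where $U<+\infty$ a.e., the $\phi_j$ are locally bounded above. In an open set where $U=-\infty$ a.e., they tend to $-\infty$ locally uniformly. The symmetric statements also hold.
\item Suppose the $\phi_j$ are vertical translates of $v_{\alpha_j}$, or of $u(t_j,\cdot)$ with $t_j\to\infty$. In an open subset of $G$ where they are locally bounded on one side, they converge locally uniformly to a continuous $[-\infty,+\infty]$-valued function, and smoothly where it is finite. The same holds in space-time for $u(t_j+\cdot,\cdot)$, along a subsequence.
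\end{enumerate}
\end{lemm}
\begin{proof}
Testing \eqref{weak} with the truncations of $\phi_j$ bounds them in $BV$, which gives the subsequence. Part 2 follows from Lemma \ref{dens}. Part 3 follows from Lemma \ref{exist} and interior regularity.

Let $E$ be either set in part 1. There are smooth nondecreasing $\Theta_j:\R\to[0,1]$ with $\|\Theta_j'\|_\infty+\|\Theta_j''\|_\infty\to0$ and $\chi_j=\Theta_j(\phi_j)\to\one_E$ in $L^1$. By \eqref{weak},
\[
\F(\eta)+\int\varrho\eta\ge0\quad(\eta\in BV),\qquad\F(\chi_j)+\int F[\phi_j]\zeta_{\phi_j}\chi_j=\int|\nabla\chi_j|(1-|X_{\phi_j}|)\to0 .
\]
By lower semicontinuity, $E$ is a minimizer and $\F(\chi_j)\to\F(\one_E)$. The measures $|\nabla\chi_j|-Y\cdot\nabla\chi_j$ therefore lose no mass at $\partial G$, and neither do the measures $|\nabla\chi_j|$. So $\int Y\cdot\nabla\chi_j\to\int Y\cdot\nabla\one_E$, and $\chi_j\to\one_E$ strictly. Taking $\eta=w(1-\chi_j)$ or $\eta=w$ in \eqref{weak} gives \eqref{cal}.

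Finally let $Z$ be a smooth field tangent to $\partial G$, and take $\eta=Z\cdot\nabla\chi_j$ in \eqref{weak}. Since $\nabla^2\chi_j\,X_{\phi_j}=\nabla(\Theta_j'W_{\phi_j})-\Theta_j''X_{\phi_j}$, integration by parts yields, with $N_j=\nabla\chi_j/|\nabla\chi_j|$,
\[
\int(\dv Z-N_j\cdot\partial_{N_j}Z)|\nabla\chi_j|-\int\chi_j\dv(fZ)-\int_{\partial G}\chi_j\dv_{\partial G}(\beta Z)\to0 .
\]
By strict convergence, the left side tends to the first variation of $\F$ at $E$.
\end{proof}

\subsection{Envelopes and slow sets}
A Lipschitz function $\phi$ is a \emph{$c$-subsolution} on an open set $\omega$ if
\[
\int X_\phi\cdot\nabla\eta+c\int\zeta_\phi\eta\le\ell(\eta)
\]
for all Lipschitz $\eta\ge0$ vanishing outside $\omega$. Supersolutions satisfy the reverse inequality.

\begin{lemm}\label{env}
Let $0\le t_0<t_1$. The function $\max_{t_0\le t\le t_1}(u(t,\cdot)-ct)$ is a $c$-subsolution where it exceeds $u(t_0,\cdot)-ct_0$. The corresponding minimum is a $c$-supersolution where it is below $u(t_0,\cdot)-ct_0$.
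\end{lemm}
\begin{proof}
Call the maximum $\phi$. Let $\mu^k_x$ be the probability on $[t_0,t_1]$ with density proportional to $e^{k(u(t,x)-ct)}$, and let $X^k(x)=\int X_u\,d\mu_x^k$. Then $X^k\cdot\nu=\beta$ on $\partial G$, and
\[
\dv X^k=\int\dv X_u\,d\mu^k_x+\frac k2\iint\big(X_{u(t)}-X_{u(s)}\big)\cdot\big(\nabla u(t)-\nabla u(s)\big)\,d\mu^k_x(t)\,d\mu^k_x(s).
\]
The last term is nonnegative, so for $\eta\ge0$,
\[
\int X^k\cdot\nabla\eta+\int\eta\Big(\int\partial_tu\,\zeta_u\,d\mu^k_x\Big)\le\ell(\eta).
\]
As $k\to\infty$, $\mu_x^k$ concentrates on the maximizing times. At these times $\nabla u=\nabla\phi$ if $\phi$ is differentiable at $x$, and $\partial_tu\ge c$ if $t_0$ is not among them. Fatou's lemma concludes. For the minimum, let $k\to-\infty$.
\end{proof}

From now on we write
\[
\phi_{c,t}=\max_{0\le s\le t}\big(u(s,\cdot)-cs\big).
\]

\begin{lemm}\label{super}
Let $c>0$, let $\omega$ be open, and let $\psi_j$ be $c$-supersolutions on $\omega\cap\{\psi_j<0\}$. Along a subsequence, the set $D=\{x\in\omega:\psi_j(x)\to-\infty\}$ has locally finite perimeter in $\omega$, and $J_c^D(w)\ge0$ for all Lipschitz $w\ge0$ with compact support in $\omega$. In particular, $D$ is $c$-slow if $\omega=\G$.
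\end{lemm}
\begin{proof}
Test with $w\chi$, where $\chi=\min(1,\psi_j^-/L)$. Since $X_{\psi_j}\cdot\nabla\chi\le-|\nabla\chi|+1/L$,
\[
\ell(w\chi)+\int w|\nabla\chi|\le\int\chi\sqrt{c^2w^2+|\nabla w|^2}+\frac1L\int w .
\]
This bounds $\chi$ locally in $BV$ for each $L$, so $\psi_j^-$ converges a.e.\ in $\omega$ along a subsequence. Let $j\to\infty$ and then $L\to\infty$, using lower semicontinuity each time.
\end{proof}

\begin{lemm}\label{sub}
Let $D$ have finite perimeter and let $c>0$.
\begin{enumerate}
\item If $a\ge c$ and $\phi$ is an $a$-subsolution on $\{\phi>0\}$, then
\begin{equation}\label{K1}
J_c^D\big((e^{c\phi}-1)^+\big)\le a|G|-(a-c)\int_{D\cap\{\phi>0\}}\zeta_\phi e^{c\phi}.
\end{equation}
If also $a>c$ and $D$ is $c$-slow, then $|D\cap\{\phi>L\}|\le Ce^{-cL/2}$, with $C$ independent of $\phi$.
\item If $\phi\in\A$, $w=e^{c\min(\phi,L)}$ and $\chi$ is Lipschitz with values in $[0,1]$, then
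\begin{equation}\label{K2}
J_c^D(\chi w)\le\int_D\chi\,(c-F[\phi])\zeta_\phi w+Ce^{cL}|D\cap\{\phi\ge L\}|+2\int_Dw|\nabla\chi| .
\end{equation}
Here the perimeter of $D$ need only be finite near the support of $\chi$.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $\tilde w$ be the argument of $J_c^D$, and put $a=F[\phi]$ in part 2. Test with $\tilde w$ times smooth strict approximations of $\one_D$ with values in $[0,1]$. This gives
\[
J_c^D(\tilde w)\le\int_D\Big(\sqrt{c^2\tilde w^2+|\nabla\tilde w|^2}-X_\phi\cdot\nabla\tilde w-a\zeta_\phi\tilde w\Big).
\]
Where $\tilde w=\Phi(\phi)$ with $\Phi'\ge c\Phi$, the square root is at most $\Phi'W_\phi$, so the integrand is at most $(\Phi'-a\Phi)\zeta_\phi$. This gives \eqref{K1}, and the triangle inequality gives \eqref{K2}.

For the measure bound, let $S_k=\{k<\phi\le k+1\}$, $k\ge0$. Testing with $\min(1,(\phi-k)^+)$ gives $\int_{S_k}W_\phi\le C$. Hence $|D\cap S_k|^2\le\int_{S_k}W_\phi\int_{D\cap S_k}\zeta_\phi\le Ce^{-ck}$ by \eqref{K1}, and we sum over $k$.
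\end{proof}

\subsection{Walls and barriers}
\begin{hypo}\label{low}
Either $d\le3$, or $G=\mathbb T^d$ and $d\le7$.
\end{hypo}
We assume this throughout the subsection. It enters only through the following known regularity result.

\begin{lemm}\label{reg}
Every equilibrium is equivalent to an open set $E$ whose boundary is a smooth compact hypersurface, with its own boundary in $\partial G$. The normal $N$ pointing into $E$ satisfies
\begin{equation}\label{wall}
\dv N+f=0\ \text{ on }\partial E,\qquad N\cdot\nu=\beta\ \text{ on }\partial E\cap\partial G .
\end{equation}
The equilibria form a compact subset of $L^1$, and $L^1$ convergence of equilibria implies smooth convergence of their boundaries.
\end{lemm}
\begin{proof}
Equilibria minimize a capillarity functional with a uniformly bounded potential, a property preserved under $L^1$ limits. For $d\le3$ the boundary of such a minimizer is a $C^{1,1/2}$ hypersurface with boundary, without singular points \cite[Theorems 1.2, 1.10 and Corollary 1.4]{DPM}. The density estimates and the $\varepsilon$-regularity theorem \cite[Sections 2 and 3]{DPM} improve $L^1$ convergence to $C^{1,\gamma}$ convergence, $\gamma<1/2$. On the torus these facts hold for $d\le7$ by \cite[Chapters 21, 26 and 28]{Ma}. Criticality gives \eqref{wall}, and Schauder estimates give the higher regularity and convergence.
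\end{proof}

A \emph{wall} is a connected component $\Sigma$ of the boundary of an equilibrium $E$. Its \emph{upper side} is the side of $E$, and the other is its \emph{lower side}. By the strong maximum principle and Hopf's lemma, two walls which meet coincide, provided the upper side of one lies in that of the other near each common point.

Take a field near $\Sigma$, tangent to $\partial G$, with normal component $-N$ on $\Sigma$. Its flow defines the graph over $\Sigma$ of any small function $\xi$. On this graph,
\[
\dv N+f=\mathscr L\xi+O(\|\xi\|_{C^2}^2),\qquad N\cdot\nu-\beta=\mathscr R\xi+O(\|\xi\|_{C^1}^2).
\]
Here $\mathscr L$ is $\Delta^\Sigma$ plus a potential, and $\mathscr R$ is a Robin operator, nondegenerate because $|\beta|<1$. Let $\mu(\Sigma)$ be the principal eigenvalue: $\mathscr L\varphi=-\mu\varphi$, $\mathscr R\varphi=0$, $\varphi>0$ on $\Sigma$. The wall is \emph{stable} if $\mu\ge0$.

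A \emph{$c$-barrier} is a smooth function $\psi$ on a collar $\{s_0<s\le s_1\}$, foliated by graphs over $\Sigma$, such that
\[
F[\psi]<c,\qquad X_\psi\cdot\nu>\beta\ \text{ on }\partial G,\qquad\psi\to+\infty\ \text{ as }s\to s_0 .
\]
Let $S=\{s=s_1\}$ be the outer leaf. Off $S$, a maximum of $v_\alpha-\psi$ cannot lie on $\partial G$, and at an interior maximum $\alpha v_\alpha<c$. The same reasoning applies to $u-c't-\psi$ for $c'\ge c$. So on the collar
\begin{equation}\label{comp}
v_\alpha\le\psi+C+\max\big(c/\alpha,\max_Sv_\alpha\big),\qquad\phi_{c',t}\le\psi+C+\max_S\phi_{c',t},
\end{equation}
with $C$ independent of $\alpha$, $t$ and $c'\ge c$.

\begin{lemm}\label{bar}
Let $\Sigma$ be a wall and $0<q<c$.
\begin{enumerate}
\item If $\mu(\Sigma)>-q(c-q)$, then $\psi=-q^{-1}\log s$ is a $c$-barrier on a collar $\{0<s\le\delta\}$ on the lower side, with $s$ comparable to the distance to $\Sigma$. The field $X_\psi$ extends smoothly to $\Sigma$, where it equals $N$. All sufficiently small $\delta$ are allowed, uniformly for walls close to $\Sigma$.
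\item If $\mu(\Sigma)<0$, there is a $c$-barrier on an arbitrarily thin collar which contains $\Sigma$ in its interior and has its outer leaf on the lower side.
\end{enumerate}
\end{lemm}
\begin{proof}
Let $N=-\nabla s/|\nabla s|$, $\psi=-q^{-1}\log(s-s_0)$ and $p=q(s-s_0)$. Then $X_\psi=N(1+p^2/|\nabla s|^2)^{-1/2}$ and
\[
F[\psi]=(1+O(p^2))\Big(q+\frac{|\nabla s|(\dv N+f)}p+O(p)\Big).
\]
Choose a smooth $\varphi_1$ with $\mathscr R\varphi_1=1$.

For part 1 take $s_0=0$ and the leaves $\xi=s\varphi+ks^2\varphi_1$. For large $k$ and small $s$ we get $X_\psi\cdot\nu>\beta$. Since $|\nabla s|=1/\varphi$ on $\Sigma$, we have $F[\psi]=q-\mu/q+O(s)<c$. All the data vary continuously with $\Sigma$.

For part 2 take the leaves $\xi=s\varphi+\theta^2\delta\varphi_1$ for $s_0=-\delta<s\le\theta\delta$, with first $\theta$ and then $\delta$ small. Then $X_\psi\cdot\nu-\beta=\theta^2\delta+O(\delta^2)>0$, and $\dv N+f=|\mu|s\varphi+O(\theta^2\delta)$. The latter is negative for $s\le-\delta/2$. Elsewhere it is at most $C\theta\delta$, while $p\ge q\delta/2$. So $F[\psi]\le q+C\theta<c$.
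\end{proof}

\section{Large time behaviour}
\subsection{First behaviour}
\begin{theo}\label{first}
In every dimension there is $\Lambda\in L^\infty(G)\cap BV(G)$, independent of $h$, such that
\[
\frac{u(T,x)}T\underset{T\to+\infty}\longrightarrow\Lambda(x)\ \text{ for a.e. }x,\qquad\alpha v_\alpha\underset{\alpha\to0}\longrightarrow\Lambda\ \text{ in }L^1(G).
\]
For $c>0$, the set $\{\Lambda\le c\}$ is the largest $c$-slow set, up to null sets. The negative part of $\Lambda$ is characterized by symmetry. Every set $\{\Lambda>c\}$, $c\in\R$, is an equilibrium. The convergence of $u/T$ is locally uniform in any open set where $\Lambda$ is constant.
\end{theo}
\begin{proof}
Let $0<c<a$ and $D_c=\{x:\inf_t(u(t,x)-ct)=-\infty\}$. Lemmas \ref{env} and \ref{super}, applied to $\min_{t\le j}(u-ct)+\|h\|_\infty$, show that $D_c$ is $c$-slow. It contains the set where $\liminf u/T<c$.

Let $D$ be any $c$-slow set. Apply Lemma \ref{sub} to $\phi_{a,T}-\|h\|_\infty$ and let $T\to\infty$. We find that $\sup_t(u-at)<\infty$ a.e.\ in $D$. As $a>c$ is arbitrary, $\limsup u/T\le c$ a.e.\ in $D$.

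Hence $\{\liminf u/T<c<\limsup u/T\}$ is null for every $c>0$, and by symmetry for every $c<0$. So the limit $\Lambda$ exists a.e. By Lemma \ref{exist} it is bounded and independent of $h$. Every $c$-slow set lies in $\{\Lambda\le c\}$. This set is the $L^1$ limit of $D_a$ as $a\downarrow c$, so it is itself $c$-slow by lower semicontinuity.

Taking $\eta=\phi=v_\alpha$ in \eqref{weak} bounds $\alpha v_\alpha$ in $BV$. Let $\tilde\Lambda$ be a subsequential limit. The function $v_\alpha-c/\alpha$ is a $c$-supersolution where it is negative and a $c$-subsolution where it is positive. By Lemma \ref{super}, $\{\tilde\Lambda<c\}$ lies in a $c$-slow set, hence in $\{\Lambda\le c\}$. By Lemma \ref{sub}, $\tilde\Lambda\le a$ on $\{\Lambda\le c\}$ for all $a>c$. Together with symmetry, this gives $\tilde\Lambda=\Lambda$.

If $c_j\downarrow c$ and $t_j\to\infty$ fast enough, the profile of $u(t_j,\cdot)-c_jt_j$ is $+\infty$ exactly on $\{\Lambda>c\}$, which is therefore an equilibrium. The last assertion follows from Lemma \ref{prof}(2), applied to $u(t_j,\cdot)-ct_j$ for arbitrary $t_j\to\infty$.
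\end{proof}

\subsection{Second behaviour}
\begin{theo}\label{second}
Assume Hypothesis \ref{low}. There are an at most countable family of disjoint connected open sets $Q\subset\G$, called chambers, numbers $\lambda_Q\ne0$, and functions $v_Q\in C^\infty(Q\cap G)\cap L^\infty_{\rm loc}(Q)$, all independent of $h$, with the following properties.
\begin{enumerate}
\item $\Lambda=\lambda_Q$ on $Q$, and $\Lambda=0$ a.e.\ outside the chambers. For each $\varepsilon>0$, only finitely many chambers have $|\lambda_Q|\ge\varepsilon$.
\item The boundary of $Q$ consists of finitely many disjoint stable walls. The pair $(v_Q,\lambda_Q)$ solves \eqref{E} in $Q$, the boundary condition holding in the sense of \eqref{weak} for Lipschitz $\eta$ with compact support in $Q$. For each wall $\Sigma$ of $Q$, $v_Q$ tends to $+\infty$ at all points of $\Sigma\cap G$, or to $-\infty$ at all of them.
\item For every initial datum and every $x_Q\in Q\cap G$, as $T\to+\infty$,
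\[
u(T,\cdot)-u(T,x_Q)\to v_Q-v_Q(x_Q),\qquad\partial_tu(T,\cdot)\to\lambda_Q\qquad\text{in }C^\infty_{\rm loc}(Q\cap G).
\]
\item If two chambers $Q,Q'$ share a wall, then $|u(T,x_Q)-u(T,x_{Q'})|\to\infty$.
\end{enumerate}
\end{theo}
\begin{proof}
By symmetry it is enough to treat $\{\Lambda>0\}$. We use three propositions, proved in Section 4.3. The first constructs the chambers from the discounted problem, which does not involve $h$.

\begin{prop}\label{static}
There is a finite or infinite chain of equilibria $\emptyset=E_0\subset E_1\subset\cdots$, with stable walls and with union $\{\Lambda>0\}$, such that $\Lambda$ is a constant $\lambda_k$ on $E_k\setminus E_{k-1}$. The $\lambda_k$ are nonincreasing, and tend to $0$ if the chain is infinite. Along one sequence $\alpha\to0$ there are constants $z_\alpha^k$, with $\alpha z^k_\alpha\to\lambda_k$, such that $v_\alpha-z^k_\alpha$ converges to a profile $V_k$ satisfying
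\begin{equation}\label{tail}
\{V_k=+\infty\}=E_{k-1},\quad\{V_k>-\infty\}=E_k,\quad|\{L\le V_k<\infty\}|\le C_{k,q}e^{-qL}\quad(0<q<\lambda_k).
\end{equation}
\end{prop}

The chambers are the components $Q$ of the sets $E_k\setminus\overline{E_{k-1}}$, with $v_Q=V_k$ and $\lambda_Q=\lambda_k$. Any two walls of the chain are equal or disjoint. We call the walls of $Q$ in $\partial E_{k-1}$ its \emph{upper walls}, and those in $\partial E_k$ its \emph{lower walls}. By Lemma \ref{prof}, $v_Q$ is locally bounded in $Q$ and bounded above near the lower walls. Inside $G$, it tends to $+\infty$ at the upper walls and to $-\infty$ at the lower walls. Passing to the limit in \eqref{weak} completes the proof of parts 1 and 2.

Fix one of the speeds $\lambda>0$, and let $\Q$ be the finite set of chambers with this speed. Let $D^-=\G\setminus\overline{E_m}$, where $m$ is the last index with $\lambda_m=\lambda$; then $\esup_{D^-}\Lambda<\lambda$. Across a lower wall of $Q\in\Q$ lies either $D^-$ or a chamber of $\Q$ with larger index $k$.

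A \emph{lower set} is the union of $D^-$ with some chambers of $\Q$ and their lower walls, such that whatever lies across these walls is also included. A lower set is open, and it lies on the lower side of each wall bounding it. Let $D_Q$ be the smallest lower set containing $Q$.

\begin{prop}\label{extr}
Let $D$ be a lower set and let $c_j\uparrow\lambda$. Let $w_j\ge0$ be Lipschitz functions, locally bounded in $D$ uniformly in $j$, with $\limsup J^D_{c_j}(w_j)\le0$. Then, along a subsequence, $w_j\to k_Qe^{\lambda v_Q}$ a.e.\ in each $Q\in\Q$ contained in $D$, for some constants $k_Q\ge0$. If an upper wall of $Q$ lies in $D$, then $k_Q=0$.
\end{prop}

For $Q\in\Q$ fix a closed ball $B_Q\subset Q\cap G$, and put $z_Q(t)=\max_{B_Q}u(t,\cdot)$. By Theorem \ref{first}, $z_Q(t)/t\to\lambda$.

\begin{prop}\label{unif}
Let $Q\in\Q$ and $c,q\in(0,\lambda)$. Uniformly in $0\le s\le t$:
\begin{enumerate}
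\item[(a)] $z_Q(t)-z_Q(s)\ge c(t-s)-C_c$;
\item[(b)] $u(t,\cdot)-z_Q(t)$ is locally bounded below in $Q$ and locally bounded above in $D_Q$;
\item[(c)] $|Q\cap\{u(t,\cdot)\ge z_Q(t)+L\}|\le C_qe^{-qL}$ for all $L$.
\end{enumerate}
\end{prop}

Fix $Q\in\Q$ and any sequence $t_j\to\infty$, and put $U_j(t,x)=u(t_j+t,x)-z_Q(t_j)$. Along a subsequence, $z_{Q'}(t_j)-z_Q(t_j)$ has a limit in $[-\infty,+\infty]$ for every $Q'\in\Q$. By (b), the chambers whose limit is less than $+\infty$ determine a lower set $D$. Let $O$ be the union of the chambers whose limit is finite. Along a further subsequence, $U_j\to U$ smoothly in $\R\times(O\cap G)$, while $U_j\to+\infty$ a.e.\ outside $D$ and $U_j\to-\infty$ a.e.\ in $D\setminus O$.

Let $0<c<c'<\lambda$. By (a) and (c), used with the exponent $c'$,
\begin{equation}\label{back}
\int_Oe^{c(U(t,\cdot)-ct)}\le Ce^{c(c'-c)t},\qquad t\le0 .
\end{equation}
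Any solution of \eqref{P} satisfies $\partial_t(\zeta\,\partial_tu)=\dv\partial_tX$ and $\partial_tX\cdot\nabla u=-\partial_t\zeta$, with $\partial_tX\cdot\nu=0$ on $\partial G$. So for $\Theta\in C_c^\infty(\R)$, evaluated at $U_j-ct$,
\[
\frac d{dt}\int(\Theta\,\partial_tU_j-\Theta')\,\zeta_{U_j}=\int(\partial_tU_j-c)(\Theta'\partial_tU_j-\Theta'')\,\zeta_{U_j}.
\]
Integrate in time and let $j\to\infty$. By bounded convergence, $U$ satisfies the same identity on $O$. By \eqref{back} we may then let $\Theta(s)$ tend to $e^{cs}$. It follows that
\[
I_c(t)=\int_O(\partial_tU-c)\,\zeta_U\,e^{c(U-ct)}\quad\text{satisfies}\quad I_c'(t)=c\int_O(\partial_tU-c)^2\zeta_U\,e^{c(U-ct)}\ge0 .
\]
By \eqref{back}, $I_c(t)\to0$ as $t\to-\infty$. Hence $I_c(0)\ge0$, and \eqref{K2} with $\chi=1$ gives
\[
\limsup_{L\to\infty}\ \limsup_{j\to\infty}\ J_c^D\big(e^{c\min(U_j(0,\cdot),L)}\big)\le-I_c(0)\le0 .
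\]

This holds for every $c<\lambda$. By a diagonal argument there are a subsequence, $c_j\uparrow\lambda$ and $L_j\to\infty$ for which $w_j=e^{c_j\min(U_j(0,\cdot),L_j)}$ satisfies $\limsup J_{c_j}^D(w_j)\le0$. These functions are locally bounded in $D$ by Lemma \ref{prof}(2). Proposition \ref{extr} then shows that $U(0,\cdot)-v_Q$ is constant on $Q$, and that $U_j(0,\cdot)\to-\infty$ in the chambers across the lower walls of $Q$. Since the sequence $t_j$ was arbitrary and $\partial_tu=F[u]$, part 3 follows. So does part 4, which is obvious when the two speeds differ.
\end{proof}

\subsection{Proofs of the propositions}
\noindent\textbf{Proof of Proposition \ref{static}.}
Start from a sequence along which $\alpha v_\alpha\to\Lambda$ a.e. Suppose $E_{k-1}$ has been constructed, and put $D=\G\setminus\overline{E_{k-1}}$. Stop if $\Lambda\le0$ a.e.\ in $D$. Otherwise put $\lambda_k=\esup_D\Lambda$, and let $c$ be the largest integer power of $2$ strictly below $\lambda_k$.

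Take $c$-barriers from Lemma \ref{bar}(1) at the walls of $E_{k-1}$. Let $K$ be the compact set obtained by removing the collars $\{0<s<\delta\}$ from $D$, and put $z_\alpha^k=\max_Kv_\alpha$. By \eqref{comp}, $\lambda_k\le\max(c,\liminf\alpha z^k_\alpha)$. So $\liminf\alpha z_\alpha^k\ge\lambda_k$, and $v_\alpha-z^k_\alpha$ is locally bounded above in $D$.

Let $V_k$ be a profile of this sequence, and let $E_k=\{V_k>-\infty\}$. By Lemma \ref{dens} at the maximum point, $V_k$ is finite on a subset of $D$ of measure at least $\varepsilon_0r^d$, where $r=\min(r_0,\operatorname{dist}(K,E_{k-1}))$. Therefore $\alpha z_\alpha^k\to\lambda_k$, and $\Lambda=\lambda_k$ wherever $V_k$ is finite. If $k\ge2$, then $V_{k-1}=-\infty$ on $D$, so $z^{k-1}_\alpha-z_\alpha^k\to+\infty$ and $V_k=+\infty$ on $E_{k-1}$. For $q<\lambda_k$, \eqref{comp} with a barrier of speed in $(q,\lambda_k)$ gives $V_k\le C-q^{-1}\log s$ near $\partial E_{k-1}$. This proves \eqref{tail}.

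Suppose a wall of $E_k$ is unstable, and take the $c$-barrier of Lemma \ref{bar}(2). On its outer leaf $v_\alpha-z_\alpha^k\to-\infty$ uniformly. By \eqref{comp}, $V_k=-\infty$ on both sides of the wall, which is absurd. So the walls of $E_k$ are stable.

Equilibria with stable walls form a compact family by Lemma \ref{reg}. Hence, as long as $\lambda_k\ge\varepsilon$, the collars can be chosen so that $r$, and with it $|E_k\setminus E_{k-1}|$, is bounded below in terms of $\varepsilon$. So either the construction stops or $\lambda_k\to0$. In both cases the $E_k$ exhaust $\{\Lambda>0\}$. We finish by taking a diagonal sequence.\qed

\medskip
\noindent\textbf{Proof of Proposition \ref{extr}.}
Let $c_*=\lambda/2$, and take $c_*$-barriers $\psi$ from Lemma \ref{bar}(1) at the walls bounding $D$. Let $\chi$ be a cutoff supported in their collars and equal to $1$ near $\partial D$, and put $\Xi=\chi X_\psi+(1-\chi)Y$. Then $|\Xi|\le1$, $\Xi\cdot\nu\ge\beta$ on $\partial G$, and $\Xi$ is the outer normal on $\partial D$. The function $\dv\Xi+f$ is bounded, and near $\partial D$ it is at most $c_*\sqrt{1-|\Xi|^2}$. The divergence theorem gives
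\[
J^D_{c_*}(w_j)\ge-C\int_{K}w_j\ge-C
\]
for some compact $K\subset D$. Since $J_c^D(w)$ is concave in $c^2$,
\[
J_\lambda^D(w_j)\le J^D_{c_j}(w_j)+\frac{\lambda^2-c_j^2}{c_j^2-c_*^2}\big(J^D_{c_j}(w_j)-J^D_{c_*}(w_j)\big)\le o(1).
\]

Let $(X_*,\zeta_*)$ be a weak-$*$ limit of $(X_{v_\alpha},\zeta_{v_\alpha})$. It has norm at most $1$ and equals $(X_{v_Q},\zeta_{v_Q})$ in each chamber. Near every point, $D$ coincides with $\G$, with $\emptyset$, or with the complement of some $E_k$. So \eqref{cal} holds for $D$ by a partition of unity, with $\varrho=\Lambda\zeta_*$. Thus
\[
J_\lambda^D(w_j)=\int_D\Big(\sqrt{\lambda^2w_j^2+|\nabla w_j|^2}-X_*\cdot\nabla w_j-\Lambda\zeta_*w_j\Big),
\]
and the integrand is nonnegative because $\Lambda\le\lambda$ in $D$.

In $Q\cap G$ we have $|X_*|<1$ locally uniformly, so $w_j$ is locally bounded in $BV$ there. Let $w$ be a limit. By lower semicontinuity, the measure $(\nabla w,\lambda w)$ is a nonnegative multiple of $(X_*,\zeta_*)$. That is, $\nabla w=\lambda w\nabla v_Q$, and so $w=k_Qe^{\lambda v_Q}$. Near an upper wall lying in $D$, $w$ is bounded and $v_Q$ is not bounded above, so $k_Q=0$.\qed

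\medskip
\noindent\textbf{Proof of Proposition \ref{unif}.}
We argue by induction on the index $k$ of $Q$. Write $z=z_Q$, $v=v_Q$, $B=B_Q$, $D=D_Q$ and $V_\alpha=v_\alpha-z^k_\alpha$. Let $Q^+$ be the union of the chambers across the upper walls of $Q$. Let $\omega$ be the open set formed by $Q$, these walls and $Q^+$. For $c<\lambda$ and $s\le t$,
\begin{equation}\label{par}
u(t,\cdot)\ge z(s)+c(t-s)-C\quad\text{locally in }Q^+ .
\end{equation}
In a chamber of speed greater than $\lambda$, this follows from Theorem \ref{first}. In a chamber $Q'\in\Q$, it follows from (a) and (b) for $Q'$, since $B\subset D_{Q'}$.

Let $K\supset B$ be the compact set obtained by removing from $D$ the collars of $(\lambda/2)$-barriers at $\partial D$. By \eqref{comp}, $\phi_{c,t}-\max_K\phi_{c,t}$ is locally bounded above in $D$, uniformly in $t$ and $c\ge\lambda/2$. We call $t$ a \emph{$c$-record} if $z(s)-cs\le z(t)-ct$ for all $s\le t$.

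\smallskip
\emph{Step 1. There is $\eta>0$ such that every equilibrium $E\supset Q^+$ with $|Q\setminus E|\le\eta$ contains $Q$.}

Otherwise there are equilibria $E^j\supset Q^+$ with $0<|Q\setminus E^j|\to0$, converging to an equilibrium $E\supset\omega$. Some wall $\Sigma_j$ of $E^j$ meets $Q$. Along a subsequence, $\Sigma_j$ converges to a wall of $E$ which meets $\overline Q$, necessarily on a lower wall $\Sigma$ of $Q$. By the maximum principle this limit is $\Sigma$, with the same orientation. Thus $\mu(\Sigma_j)\to\mu(\Sigma)\ge0$.

Lemma \ref{bar}(1) provides $(\lambda/2)$-barriers at $\Sigma_j$ on collars of a fixed small width. For large $j$, the outer leaf lies strictly on the lower side of $\Sigma$, where $V_\alpha\to-\infty$. By \eqref{comp}, $V_\alpha\to-\infty$ in the whole collar. This is absurd, because the collar meets $Q$.

\smallskip
\emph{Step 2. There are $c_1<\lambda$ and $C$ such that, for each $c\in[c_1,\lambda)$ and all large $t$,}
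\begin{align}
&\max_K\phi_{c,t}\le\max_B\phi_{c,t}+C,\label{r1}\\
&|Q\cap\{u(t,\cdot)<z(t)-C\}|\le\eta\quad\text{if $t$ is a $c$-record.}\label{r2}
\end{align}

Otherwise one of these fails, with $C=j$, for some $c_j\uparrow\lambda$ and arbitrarily large $t_j$. Put $\phi_j=\phi_{c_j,t_j}$, and choose $t_j$ so large that $m_j=\max_K\phi_j\to\infty$. By Lemma \ref{env} and \eqref{K1} with $a=c_j$, the functions
\[
w_j=e^{-c_jm_j}\big(e^{c_j\phi_j}-e^{c_j\|h\|_\infty}\big)^+
\]
satisfy $J^D_{c_j}(w_j)\le Ce^{-c_jm_j}\to0$. They tend to $0$ a.e.\ in $D^-$ by Theorem \ref{first}. Every chamber of $\Q$ in $D$ other than $Q$ has an upper wall in $D$. So by Proposition \ref{extr}, $w_j\to k_Qe^{\lambda v}\one_Q$ a.e.\ in $D$ along a subsequence.

Lemma \ref{dens}, applied to $u$ at the time and point where $m_j$ is attained, shows that $k_Q>0$. Thus $\phi_j-m_j\to v+b$ a.e.\ in $Q$ for some $b\in\R$, and
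\begin{equation}\label{touch}
\liminf_j\ \max_B(\phi_j-m_j)\ge\max_Bv+b .
\end{equation}
So \eqref{r1} does not fail for large $j$, and the $t_j$ must be records at which \eqref{r2} fails.

For $t\le0$, the functions $u(t_j+t,\cdot)-c_jt_j-m_j$ are at most $\phi_j-m_j+c_jt$. By Lemma \ref{prof}(3), a subsequence converges in $(-\infty,0]\times(Q\cap G)$ to a continuous function $U\le v+b+\lambda t$, which is a smooth solution where it is finite. Since the $t_j$ are records, \eqref{touch} forces equality at some point of $\{0\}\times B$. By the strong maximum principle, the set where $U(0,\cdot)=v+b$ is open and closed in $Q\cap G$. Hence $u(t_j,\cdot)-z(t_j)\to v-\max_Bv$ in $Q\cap G$, which contradicts the failure of \eqref{r2}.

Steps 1 and 2, \eqref{par} and Lemma \ref{prof} now give the following, for fixed $c\in[c_1,\lambda)$:
\begin{equation}\label{r3}
u(t,\cdot)-z(t)\ \text{ is locally bounded below in $\omega$, uniformly over all $c$-records $t$.}
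\end{equation}
Indeed, if $U$ is a profile along records tending to infinity, the equilibrium $\{U>-\infty\}$ satisfies the assumptions of Step 1, and so it contains $\omega$.

\smallskip
\emph{Step 3. Proof of (a).} We may assume $c\ge c_1$. If (a) fails, there are $c$-records $s_j$ and times $t_j>s_j$ with
\[
z(t_j)-z(s_j)-c(t_j-s_j)\to-\infty .
\]
Here $s_j\to\infty$, because $z(t)-ct$ is bounded below. Put
\[
\psi_j=\min_{s_j\le t\le t_j}\big(u(t,\cdot)-c(t-s_j)\big)-z(s_j).
\]
By Lemma \ref{env} and \eqref{r3}, on each open $\omega'\Subset\omega$ the function $\psi_j$ is a $c$-supersolution where $\psi_j<-C_{\omega'}$. By Lemma \ref{super} and a diagonal argument, the set $D'\subset\omega$ where $\psi_j\to-\infty$ satisfies $J_c^{D'}(w)\ge0$ for all $w\ge0$ with compact support in $\omega$. It contains $B$, and by \eqref{par} it lies in $Q$, up to a null set.

Choose cutoffs $\chi_\delta$ with compact support in $\omega$, equal to $1$ on $Q$ outside the $\delta$-neighbourhood of the lower walls, with $|\nabla\chi_\delta|\le C/\delta$. Apply \eqref{K2} to $V_\alpha$ and let $\alpha\to0$:
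\[
0\le(c-\lambda)\int_{D'}\chi_\delta\,\zeta_v\,e^{c\min(v,L)}+Ce^{cL}|Q\cap\{v\ge L\}|+2\int_Qe^{c\min(v,L)}|\nabla\chi_\delta| .
\]
The last term vanishes as $\delta\to0$, because $v\to-\infty$ at the points of the lower walls in $G$. The middle term vanishes as $L\to\infty$, by \eqref{tail} with $q>c$. We obtain $(\lambda-c)\int_B\zeta_ve^{cv}\le0$, a contradiction.

\smallskip
\emph{Step 4. Proof of (b) and (c).} Take $\max(c_1,q,\lambda/2)<c<c'<\lambda$. If $s$ is the last $c$-record in $[0,t]$, then (a) gives
\[
c'(t-s)-C\le z(t)-z(s)\le c(t-s).
\]
So $t-s\le C$, and the lower bound in (b) follows from \eqref{r3} and $|\partial_tu|\le M$.

By \eqref{r1} and (a), $\max_K\phi_{c,t}\le z(t)-ct+C$. Hence $\phi_{c,t}+ct-z(t)$, which dominates $u(t,\cdot)-z(t)$, is locally bounded above in $D$. This completes (b). Finally apply \eqref{comp} with the barriers of Lemma \ref{bar}(1) for the pair $(q,c)$. We get $u(t,\cdot)-z(t)\le C-q^{-1}\log\operatorname{dist}(\cdot,\partial D)$ near $\partial D$, and (c) follows.\qed

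\section{Application to constant contact angles and laminar media}
In the two classical settings, Theorem \ref{second} describes the whole graph.

\begin{corr}
Assume one of the following:
\begin{enumerate}
\item $G$ is any smooth bounded domain of $\R^2$ or $\R^3$, $f=0$, and $\beta$ does not vanish, for example $\beta$ is a nonzero constant;
\item $G=\mathbb T^d$ with $2\le d\le7$, and $f>0$.
\end{enumerate}
Then finitely many disjoint stable walls, independent of $h$, divide $\G$ into finitely many chambers. In each chamber $Q$, every solution satisfies $\nabla u(T,\cdot)\to\nabla v_Q$ and $\partial_tu(T,\cdot)\to\lambda_Q$ in $C^\infty_{\rm loc}(Q\cap G)$. In case 1 the walls are segments or minimal surfaces meeting $\partial G$ at the prescribed angle.
\end{corr}
\begin{proof}
It suffices to show that $|\Lambda|$ is bounded away from $0$. In case 2, comparison with $\min h+t\min f$ gives $\Lambda\ge\min f$.

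In case 1, suppose first that $\beta>0$. For small $\delta$, the function $\psi=\delta|x|^2$ satisfies $X_\psi\cdot\nu<\beta$ and $F[\psi]\ge\delta$. Comparison gives $\Lambda\ge\delta$. The case $\beta<0$ is symmetric. (When $\partial G$ is disconnected, the assumption in case 1 is understood to mean that $\beta$ has one strict sign on all of $\partial G$.)
\end{proof}

Together with Huisken's theorem \cite{Hu} for $\beta=0$, this settles the limiting shape for every constant angle and every smooth bounded domain in dimensions two and three.

\begin{rema}
The number of speeds can be arbitrarily large. Let $f=0$ and let $\beta>0$ be constant. Suppose $G$ narrows like a funnel at the section $\{x_1=0\}$, in the sense that $e_1\cdot\nu>\beta$ there. On $D=G\cap\{x_1<0\}$ put $\Xi=\chi e_1+(1-\chi)Y$. Here $\chi(x_1)$ equals $1-x_1^2$ near $0$, takes values in $[0,1)$ for $x_1<0$, and has small support. Then $\Xi\cdot\nu\ge\beta$ and $\dv\Xi\le c\sqrt{1-|\Xi|^2}$, with $c$ depending only on $D$. So $D$ is $c$-slow, and $\Lambda\le c$ in $D$.

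Now let the rest of $G$ contain a tube of length $1$ and radius $\delta$. A fixed nonzero cutoff $w$ of the axial variable satisfies $J^G_c(w)\le C\delta^{d-1}-\beta\delta^{d-2}/C<0$ for small $\delta$. Hence no $c$-slow set contains the tube, and $\Lambda>c$ on a part of it of positive measure. Repeating the construction with thinner and thinner tubes produces any number of distinct speeds. In such domains \eqref{E} has no solution.
\end{rema}

\end{document}
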